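\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\R{{\mathbf{R}}}
\newcommand\C{{\mathbf{C}}}
\newcommand\E{{\mathrm{E}}}
\newcommand\T{{\mathbf{T}}}
\newcommand\eps{{\varepsilon}}
\newcommand\bigO{{\mathcal{O}}}
\newcommand\Cone{{\mathcal{C}}}
\newcommand\Pot{{\mathcal{R}}}
\newcommand\PP{{\mathcal{P}}}
\newcommand\LL{{\mathcal{L}}}
\newcommand\NN{{\mathcal{N}}}
\newcommand\FF{{\mathcal{F}}}
\newcommand\EE{{\mathcal{E}}}
\newcommand\Dil{{\operatorname{Dil}}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{question}[subsection]{Question}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}

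\title[Singularities of two-dimensional wave maps]{Singularities of two-dimensional wave maps. Arbitrary collisions of harmonic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The regularity theory of two-dimensional wave maps shows that singularities are caused by harmonic spheres concentrating along timelike rays. We prove a converse. Take finitely many timelike rays ending at, or issuing from, one point of spacetime, and assign to each a harmonic sphere obeying a mild nondegeneracy condition, all with the same value at infinity. We construct a wave map that is smooth away from this point, and that absorbs and emits exactly these spheres there. No symmetry is assumed, and the spheres may be unstable.

In particular, smooth data with values in $S^2$ can form a singularity at which any number of bubbles and antibubbles collide, with any distinct velocities. As another consequence, smooth data can have two weak solutions whose energy never exceeds its initial value.
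\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the singularities of wave maps in the energy-critical dimension. We begin with some notation.

We write $z=(t,x)$ for points of Minkowski space $\R^{1+2}$. Greek indices are raised with the metric $-dt^2+dx^2$, so that $\Box=-\partial_t^2+\Delta$, and we identify $\R^2$ with $\C$ when convenient. Let $N$ be a smooth Riemannian manifold, isometrically embedded in some $\R^q$. Its curvature tensor $R$ is normalised so that $\langle R(X,Y)Y,X\rangle>0$ on the round sphere. A smooth map $\phi$ into $N$ is a \emph{wave map} if
\[ \tau(\phi):=D^\alpha\partial_\alpha\phi=0, \]
where $D$ is the pullback of the Levi-Civita connection. The energy
\[ \E(\phi[t]):=\frac12\int_{\R^2}|\nabla_{t,x}\phi(t,x)|^2\ dx \]
is conserved. The static solutions of finite energy are harmonic maps $Q:\R^2\to N$. When their image is precompact they extend smoothly to $S^2=\R^2\cup\{\infty\}$ \cite{su}. A \emph{harmonic sphere} is a non-constant harmonic map on $S^2$. It is always weakly conformal.

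Hyperbolic space has no harmonic spheres. The series of papers of Tao that ends with \cite{tao} shows that wave maps into this target are globally regular; see also \cite{ks}. For any compact target, Sterbenz and Tataru \cite{st1}, \cite{st2} proved that a Lorentz transform of a harmonic sphere bubbles off at every singularity. For round spheres, Grinis \cite{grinis} showed that, along a sequence of times, the energy concentrating strictly inside the light cone is carried by harmonic spheres located on finitely many timelike rays. The soliton resolution conjecture predicts such a picture in general, and is known under equivariant symmetry \cite{dkmm}, \cite{jl}. These results bound what can happen, and lead to the opposite problem.

\begin{question}[Realisation of bubbles]\label{quest}
Which collections of rays and harmonic spheres arise at a singularity of a wave map with smooth initial data?
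\end{question}

Blowup by a single equivariant bubble was established in \cite{kst}, \cite{rs}, \cite{rr}; see also \cite{carstea} for surfaces of revolution, \cite{jlr} for prescribed radiation, and \cite{kms} for non-equivariant perturbations. Concentric towers of equivariant bubbles were constructed in \cite{jk}, \cite{kp}. In all the published finite time examples that we know of, only one ray is involved. We shall show that the number of rays and their velocities are subject to no restriction at all.

The \emph{Jacobi operator} of a harmonic sphere $Q=Q(y)$ acts on sections of $Q^*TN$ by
\[ LY:=-D_lD_lY-R(Y,\partial_lQ)\partial_lQ, \]
with summation over $l=1,2$. Solutions of $LY=0$ are \emph{Jacobi fields}. The fields $\partial_1Q,\partial_2Q$ are Jacobi fields of size $O(|y|^{-2})$.

\begin{definition}[Admissible sphere]\label{adm}
A harmonic sphere $Q$ is \emph{admissible} if
\begin{itemize}
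\item[(i)] it is an immersion at the point $\infty\in S^2$;
\item[(ii)] every Jacobi field on $\R^2$ of size $O(|y|^{-2})$ is a linear combination of $\partial_1Q$ and $\partial_2Q$;
\item[(iii)] $\int_{\R^2}y|\nabla Q|^2\ dy=0$.
\end{itemize}
\end{definition}

The last condition can always be achieved by a translation. In Appendix \ref{examples} we check the first two for conformal diffeomorphisms onto any Riemannian two-sphere, for equatorial two-spheres in round spheres, and for all nondegenerate minimal spheres.

Our bubbles will concentrate at roughly the scale
\begin{equation}\label{lambda}
\lambda(t):=\exp(-\log^2t).
\end{equation}

\begin{definition}[Configuration]\label{config}
Let $p\in N$. A \emph{configuration} is a finite family of \emph{bubbles}, the $j^{\rm th}$ of which consists of the following.
\begin{itemize}
\item An admissible sphere $Q_j$ with $Q_j(\infty)=p$.
\item Coordinates $(t_j,x_j)$ obtained from $(t,x)$ by a Lorentz transformation, which may reverse time. The rays $\ell_j:=\{t_j>0,\ x_j=0\}$ are required to be distinct.
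\item A function $\zeta_j(t)=\lambda(t)e^{\theta_j(t)}$, where $\theta_j:(0,1/10]\to\C$ is smooth and $\theta_j^{(k)}(t)=O_k(t^{-k})$ for all $k\geq1$.
\end{itemize}
For small $t_j>0$ we set $\Phi_j:=Q_j(x_j/\zeta_j(t_j))$. We write $j\in J_-$ (the bubble is \emph{incoming}) if $\ell_j$ lies in $\{t<0\}$, and $j\in J_+$ (it is \emph{outgoing}) otherwise. The \emph{velocity} $v_j$ is defined by $\ell_j\subset\{x=v_jt\}$.
\end{definition}

Our main result is the following.

\begin{theorem}[Arbitrary collisions]\label{main}
Fix a configuration and $\eps_0>0$. Then there exist $t_0>0$, a smooth wave map $\psi$ on the slab $[-t_0,t_0]\times\R^2$, and a smooth wave map $\phi$ on the same slab with the origin removed, with the following properties.
\begin{itemize}
\item[(i)] (Smooth radiation) The map $\psi$ equals $p$ outside a compact set and has energy at most $\eps_0$. One has $\phi=\psi$ in the region $|x|\geq|t|$.
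\item[(ii)] (Bubbles) In the region $|x|\leq\pm t$, the remainder
\[ r:=\phi-p-\sum_{j\in J_\pm}(\Phi_j-p) \]
obeys $|r|+|\nabla_{t,x}r|=O_k(|t|^k)$ for every $k$.
\item[(iii)] (Energy) For $\pm t>0$,
\[ \E(\phi[t])=\E(\psi)+\sum_{j\in J_\pm}(1-|v_j|^2)^{-1/2}\,\E(Q_j). \]
\end{itemize}
\end{theorem}

The incoming and outgoing bubbles need not be related in any way, and either family may be empty. We record two consequences.

\begin{corollary}[Collisions in the two-sphere]\label{sphere}
Let $N$ be $S^2$ with any smooth metric. Let $v_1,\ldots,v_K$ be distinct points of the open unit disk, and let $d_1,\ldots,d_K\in\{-1,+1\}$. Then there is smooth initial data, constant outside a compact set, whose evolution breaks down in finite time at exactly one point. At this point $K$ bubbles, of degrees $d_j$ and velocities $v_j$, concentrate simultaneously. One can also arrange that every bubble rotates infinitely often, and that the ratio of any two of their scales has lower limit $0$ and upper limit $\infty$.
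\end{corollary}

\begin{corollary}[Non-uniqueness after blowup]\label{nonunique}
Suppose that $N$ has an admissible sphere. Then there is smooth initial data, constant outside a compact set, with two different weak solutions on a common time interval. Both are smooth away from one point of spacetime, and have energy bounded by that of the data. One of them conserves energy at all times but one.
\end{corollary}

Corollary \ref{nonunique} is a hyperbolic counterpart of reverse bubbling for the heat flow \cite{topping}. Non-convergence of bubbles was previously obtained in \cite{em} for specially constructed targets.

\begin{remark}
Theorem \ref{main} does not settle all of Question \ref{quest}. We place only one sphere on each ray, we do not treat inadmissible spheres, and we make no claim of stability. Some condition on the spheres is natural here: by \cite{jyz}, a $k$-equivariant wave map into $S^2$ with $k\geq2$ cannot blow up with smooth radiation, and the relevant spheres violate Definition \ref{adm}(i).
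\end{remark}

\subsection{Overview of the argument}

After preliminaries in Sections \ref{notation}--\ref{free-sec}, we build an approximate solution of infinite order in Section \ref{approx-sec}. We repair it to an exact solution in Sections \ref{energy-sec} and \ref{repair-sec}. The results above are deduced in Section \ref{conclusion}.

Three observations keep the proof short. First, with the choice \eqref{lambda}, all powers of $t$ and all dilations of $t$ are negligible compared with powers of $\lambda$. This removes the singularity on the light cone that accompanies polynomial rates. Second, a free wave can have any rapidly decaying $2$-jet that the wave equation permits along several rays at once (Lemma \ref{jets}). We use this freedom in place of modulation equations, and it is the reason that the velocities are unconstrained. Third, a multiplier that follows each bubble gives an energy estimate losing only a fixed power of $\lambda$, with no orthogonality conditions.

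Much of the framework is borrowed. The alternation of elliptic and hyperbolic corrections comes from Krieger, Schlag, and Tataru \cite{kst}. The use of radiation to drive a bubble appears in \cite{jlr} and \cite{pillai}. Solving away from the singular time goes back to Merle \cite{merle}, and is combined with Borel summation in \cite{swz}. The topological treatment of unstable modes is that of C\^ote, Martel, and Merle \cite{cmm}. Our multiplier is a relative of the energy-virial functionals in \cite{rsz}, \cite{jendrej}. The closest analogues of Theorem \ref{main} concern the scalar energy-critical wave equation: travelling multi-solitons were constructed by Martel and Merle \cite{mm}, and solitons converging in finite time along different rays by Kadar \cite{kadar}.

\section{Notation}\label{notation}

\subsection{Asymptotic notation}

We write $X\lesssim Y$ or $X=O(Y)$ for $|X|\leq CY$. The constant may depend on $N$, the configuration, $\eps_0$, the number of derivatives being estimated, and the exponents in the estimate. An estimate involving $\eps$ is asserted for every $\eps>0$. We write $\langle y\rangle:=(1+|y|^2)^{1/2}$. We fix a smooth cutoff $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

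Set $b:=\lambda'/\lambda=2|\log t|/t$. For small $t$ the function $b$ is decreasing, $tb\to\infty$ as $t\to0$, and
\begin{equation}\label{scale}
t^{-1}\leq b\lesssim\lambda^{-\eps},\qquad |b^{(k)}|\lesssim t^{-k}b,\qquad \lambda(Ct)\lesssim_C\lambda(t)^{1-\eps}.
\end{equation}
With $\lambda_j:=|\zeta_j|$ and $\mu_j:=\zeta_j'/\zeta_j$, we also have
\begin{equation}\label{scale-j}
\lambda^{1+\eps}\lesssim\lambda_j\lesssim\lambda^{1-\eps},\qquad|\mu_j|\leq2b,\qquad|\mu_j^{(k)}|\lesssim t^{-k}b.
\end{equation}

\subsection{The reference map}

Let $c>0$ be a small constant depending only on the rays, and set $\Cone_j(s):=\{t_j>0,\ |x_j|\leq sct_j\}$. We take $c$ so small that the cones $\Cone_j(4)$ are disjoint and lie inside the light cone. One further smallness condition is imposed in Section \ref{energy-sec}. Let $\chi_j:=\chi(|x_j|/ct_j)$, extended by zero to $t_j\leq0$.

For small $|t|$ we define a map $\Phi$ as follows. It equals $\Phi_j$ on $\Cone_j(2)$, it equals
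\[ \exp_p\big(\chi(|x_j|/2ct_j)\exp_p^{-1}\Phi_j\big) \]
on the rest of $\Cone_j(4)$, and it equals $p$ elsewhere. Let $\Pi$ be the orthogonal projection of $\R^q$ onto $T_\Phi N$. A \emph{section} is an $\R^q$-valued function $u$ with $\Pi u=u$, so that $D_\alpha u=\Pi\partial_\alpha u$.

When working in a single cone $\Cone_j(4)$, we abbreviate $(t_j,x_j)$ as $(t,x)$, and write
\[ y:=x/\zeta_j(t),\qquad\rho:=\lambda_j\langle y\rangle=(\lambda_j^2+|x|^2)^{1/2}. \]
We let $L_j$ be the Jacobi operator of $\Phi_j(t,\cdot)$ in the variable $x$. In the variable $y$ it is $\lambda_j^{-2}$ times the Jacobi operator of $Q_j$.

\subsection{Function spaces}

Let $|z|$ be the Euclidean norm.

\begin{definition}[Weighted classes]
A smooth function $f$ on a punctured neighbourhood of the origin lies in $A^{a,\beta}$ if, with $\lambda=\lambda(|z|)$,
\begin{align*}
|\partial_t^i\nabla_x^kf|&\lesssim\lambda^{a-\eps}\rho^{\beta-k}&&\text{in each }\Cone_j(1),\\
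|\partial^kf|&\lesssim\lambda^{a-\eps}&&\text{outside these cones},
\end{align*}
for all $i,k\geq0$. We call $f$ \emph{flat} if it lies in $A^{a,0}$ for all $a$.
\end{definition}

We identify functions that agree near the origin. By \eqref{scale}, the two types of bound are equivalent in $\Cone_j(4)\backslash\Cone_j(1/2)$. Exponents add under multiplication, any derivative maps $A^{a,\beta}$ to $A^{a,\beta-1}$, and
\begin{equation}\label{incl}
A^{a,\beta}\subset A^{a-s,\beta+s}\cap A^{a,\beta-s}\qquad(s\geq0).
\end{equation}
Since $Q_j$ is smooth on $S^2$, we have $|\nabla^kQ_j|\lesssim\langle y\rangle^{-1-k}$ for $k\geq1$. Hence
\begin{equation}\label{phi-class}
\Phi,\Pi,\chi_j\in A^{0,0},\qquad\partial\Phi,\partial\Pi\in A^{1,-2},\qquad\tau(\Phi)\in A^{1,-1}.
\end{equation}

\subsection{Schematic notation}

For a uniformly small section $u$, set
\[ \PP(u):=(d_u\exp_\Phi)^{-1}\tau(\exp_\Phi u). \]
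Thus $\exp_\Phi u$ is a wave map exactly when $\PP(u)=0$. By the chain rule, $\PP(u)-D^\alpha D_\alpha u$ is the sum of a linear function of $\tau(\Phi)$ and a quadratic form in $(\partial\Phi,Du)$, with coefficients smooth in $(\Phi,u)$. The linearisation of $\PP$ at zero is
\[ \LL u:=D^\alpha D_\alpha u+R(u,\partial^\alpha\Phi)\partial_\alpha\Phi. \]
Taylor expansion of the coefficients therefore gives $\PP(u)=\tau(\Phi)+\LL u+\NN(u)$, where
\begin{equation}\label{nonlin}
\NN(u)=\bigO(u^2\tau(\Phi))+\bigO(u^2\,\partial\Phi\,\partial\Phi)+\bigO(u\,\partial\Phi\,Du)+\bigO(Du\,Du).
\end{equation}
Here $\bigO(X)$ denotes a linear function of the tensor $X$ with coefficients smooth in $(\Phi,u)$. In $\Cone_j(2)$ we have
\begin{equation}\label{L-split}
\LL u=-L_ju-D_t^2u-R(u,\partial_t\Phi)\partial_t\Phi.
\end{equation}

\section{The Jacobi operator}

In this section $Q$ is a fixed admissible sphere. By conformality,
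\[ \langle\partial_lQ,\partial_mQ\rangle=e\,\delta_{lm},\qquad e:=\tfrac12|\nabla Q|^2. \]
Let $S^\beta$ be the Fr\'echet space of smooth sections $f$ of $Q^*TN$ with $|\nabla^kf|\lesssim\langle y\rangle^{\beta-k}$ for all $k$. Let $S^{-1}_\perp$ consist of those $f\in S^{-1}$ with $\int\langle f,\partial_lQ\rangle\ dy=0$ for $l=1,2$.

\begin{lemma}[Right inverses]\label{inverse}
The operator $L$ has continuous linear right inverses $H_1:S^{-1}_\perp\to S^{5/4}$ and $H_2:S^0\to S^{9/4}$.
\end{lemma}

\begin{proof}
Let $W^k_\delta$ be the space of sections with
\[ \sum_{i\leq k}\int\langle y\rangle^{2(i-\delta-1)}|\nabla^iu|^2\ dy<\infty. \]
In a frame that is smooth at $\infty\in S^2$, the operator $|y|^2L$ is asymptotic to minus the Laplacian of the cylinder, whose indicial roots are the integers. We use the Fredholm theorem of Lockhart and McOwen \cite{lm}, which in this setting asserts the following. For non-integer $\delta$, the map $L:W^2_\delta\to W^0_{\delta-2}$ is Fredholm, and its range is the annihilator of the Jacobi fields in $W^0_{-\delta}$.

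By interior estimates, such a Jacobi field lies in $S^{-\delta}$. The Jacobi equation is conformally invariant, so for $\delta>0$ the field extends smoothly over $\infty$, where it vanishes to order at least $\lceil\delta\rceil$. For $\delta=5/4$ it is therefore a combination of $\partial_1Q,\partial_2Q$, by Definition \ref{adm}(ii). For $\delta=9/4$ it is zero, since by Definition \ref{adm}(i) a non-trivial such combination has size comparable to $|y|^{-2}$.

Choose a bounded right inverse on the range in each case. By interior estimates it also maps $W^k_{\delta-2}$ to $W^{k+2}_\delta$ boundedly. The claim follows from the continuous inclusions $S^\beta\subset\bigcap_kW^k_\delta\subset S^\delta$, valid for $\beta<\delta$.
\end{proof}

For $\mu\in\C$, let $\Lambda_\mu$ be the vector field $(\mu y)\cdot\nabla_y$.

\begin{lemma}[No net force]\label{force}
The sections $\Lambda_\mu Q$ and $D_{\Lambda_\mu}\Lambda_\mu Q$ lie in $S^{-1}_\perp$.
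\end{lemma}

\begin{proof}
Both lie in $S^{-1}$. Write $\Lambda_\mu=\Lambda^m\partial_m$. Then $\langle\Lambda_\mu Q,\partial_lQ\rangle=\Lambda^le$, which has integral zero by Definition \ref{adm}(iii). Next,
\[ D_{\Lambda_\mu}\partial_lQ=D_l(\Lambda_\mu Q)-(\partial_l\Lambda^m)\partial_mQ, \]
and therefore
\[ \langle D_{\Lambda_\mu}\Lambda_\mu Q,\partial_lQ\rangle=\Lambda_\mu(\Lambda^le)-\tfrac12\partial_l|\Lambda_\mu Q|^2+(\partial_l\Lambda^m)\Lambda^me. \]
The $\partial_l\Lambda^m$ are constants, $\Lambda^le=O(\langle y\rangle^{-3})$, and $|\Lambda_\mu Q|^2=O(\langle y\rangle^{-2})$. Integrating by parts and using (iii) again, we see that each term has integral zero.
\end{proof}

\begin{lemma}[Negative modes]\label{negative}
There are finitely many (possibly no) $L^2$-orthonormal Schwartz sections $Y_\nu$, and numbers $\kappa_\nu>0$, such that $LY_\nu=-\kappa_\nu^2Y_\nu$ and
\[ \int\langle Lw,w\rangle\ dy\geq-\sum_\nu\kappa_\nu^2\Big(\int\langle w,Y_\nu\rangle\ dy\Big)^2 \]
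for all smooth compactly supported sections $w$.
\end{lemma}

\begin{proof}
The quadratic form of $L$ is conformally invariant, and has finite index on the compact surface $S^2$. Hence the negative spectral subspace of $L$ on $L^2(\R^2)$ is finite dimensional, and is spanned by eigenfunctions. These decay exponentially with all derivatives, because the potential tends to zero at infinity. Now apply the spectral theorem.
\end{proof}

\section{Free waves with prescribed jets}\label{free-sec}

Let $a>0$. Let $\FF^a$ be the space of germs at $0$ of smooth functions on $\R$ that vanish on $(-\infty,0]$, and all of whose derivatives are $O(\lambda(t)^{a-\eps})$. It is preserved by differentiation, by integration from $0$, and, thanks to \eqref{scale}, by the dilations $\Dil_\kappa f(t):=f(\kappa t)$, $\kappa>0$.

\begin{lemma}[Inverting sums of dilations]\label{dilation}
Let $\kappa_0>\kappa_1>\ldots>\kappa_n>0$, and let $a_0,\ldots,a_n\in\C$ with $a_0\neq0$. Then $\sum_ia_i\Dil_{\kappa_i}$ is invertible on $\FF^a$.
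\end{lemma}

\begin{proof}
We may normalise $a_0=\kappa_0=1$ and $n\geq1$. Write the operator as $1-U$, and let $B:=\sum_{i\geq1}|a_i|$. Observe that $\lambda(st)\leq\lambda(s)\lambda(t)$ for $0<s,t\leq1$. For $f\in\FF^a$, $\eps<a/2$ and small $t$ we thus have
\[ |\partial_t^kU^mf(t)|\lesssim B^m\lambda(\kappa_1^m)^{a/2}\lambda(t)^{a-\eps}, \]
uniformly in $m$. Since $\lambda(\kappa_1^m)=\exp(-m^2\log^2\kappa_1)$, the Neumann series converges.
\end{proof}

For $k=0,1,2$, let $\partial_j^{[\pm k]}:=(\partial_{x_j^1}\pm\sqrt{-1}\,\partial_{x_j^2})^k$.

\begin{lemma}[Prescribing jets on several rays]\label{jets}
Let $g_{j,k}\in\FF^a$ for each bubble $j$ and each $-2\leq k\leq2$, with $g_{j,-k}=\overline{g_{j,k}}$. Then there is a real solution $u$ of $\Box u=0$ near the origin, all of whose derivatives are $O(\lambda(|z|)^{a-\eps})$, such that $\partial_j^{[k]}u=g_{j,k}(t_j)$ on $\ell_j$ for all $j,k$.
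\end{lemma}

\begin{proof}
For $f\in\FF^a$ and $\omega\in S^1$, the plane wave $f(t+\omega\cdot x)$ obeys the required bounds and vanishes in the past light cone. By time reversal and superposition, it thus suffices to treat the outgoing rays using such waves. Suppose that there are $K$ of these rays. Rotating or reflecting $x_j$ does not affect the claim, so we may assume that the coordinates $(t_j,x_j)$ are given by pure boosts.

Write $v_j=2a_j/(1+|a_j|^2)$, where the $a_j$ are distinct points of the open unit disk. A direct computation gives
\[ t+\omega\cdot x=c_j(\omega)\big(t_j+\omega_j(\omega)\cdot x_j\big), \]
where
\[ c_j(\omega):=\frac{|1+\overline{a_j}\omega|^2}{1-|a_j|^2},\qquad\omega_j(\omega):=\frac{\omega+a_j}{1+\overline{a_j}\omega}. \]
On the unit circle we then have
\[ c_j(\omega)^{-3}\omega_j(\omega)^k=(1-|a_j|^2)^3\,\omega^3\,(\omega+a_j)^{k-3}(1+\overline{a_j}\omega)^{-k-3}. \]
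After removing the factor $\omega^3$, this is a rational function with exactly one pole in the closed disk, located at $-a_j$ and of order $3-k$. These $5K$ functions are therefore linearly independent. We may thus choose $\omega^{(1)},\ldots,\omega^{(5K)}\in S^1$ for which the square matrix
\begin{equation}\label{matrix}
\big(c_{jl}^{-3}\omega_{jl}^k\big)_{(j,k),l},\qquad c_{jl}:=c_j(\omega^{(l)}),\quad\omega_{jl}:=\omega_j(\omega^{(l)}),
\end{equation}
is invertible.

We look for $u$ in the form $\sum_lf_l(t+\omega^{(l)}\cdot x)$. On $\ell_j$ we have
\[ \partial_j^{[k]}u=\partial_{t_j}^{|k|}\sum_l\omega_{jl}^kf_l(c_{jl}t_j). \]
It therefore suffices to solve
\[ \sum_l\omega_{jl}^k\Dil_{c_{jl}}f_l=\tilde g_{j,k}, \]
where $\tilde g_{j,k}\in\FF^a$ is the $|k|$-fold primitive of $g_{j,k}$. The entries of this system commute. Its determinant is a finite linear combination of dilations, which is non-trivial because the substitution $\Dil_\kappa\mapsto\kappa^{-3}$ turns it into the determinant of \eqref{matrix}. By Lemma \ref{dilation} and Cramer's rule, there is a solution with $f_l\in\FF^a$. Finally, take the real part of $u$.
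\end{proof}

\begin{proposition}[Solutions vanishing on the rays]\label{outer}
Let $a>0$ and $g\in A^{a,9/4}$. Then there exists $w\in A^{a,3}$ with $\Box w=g$ near the origin.
\end{proposition}

\begin{proof}
We may take $g$ to be scalar and supported close to the origin. Split $g=g_0+\sum_jg_j$, where $g_j:=\chi_jg$. All derivatives of $g_0$ are $O(\lambda^{a-\eps})$. Let $w_0$ solve $\Box w_0=g_0$ with zero data at $t=0$. By energy estimates, finite speed of propagation and \eqref{scale}, all derivatives of $w_0$ are also $O(\lambda^{a-\eps})$.

Now work in the coordinates of the $j^{\rm th}$ bubble. Since $|x|^{-3/4}$ is locally square integrable,
\[ \|\partial_t^ig_j(t)\|_{H^3(\R^2)}\lesssim\lambda(t)^{a-\eps}\qquad(i\geq0). \]
Let $w_j$ solve $\Box w_j=g_j$ and vanish for $t\leq0$. It is supported in $|x|\leq t$, and the energy estimate bounds $\partial_t^iw_j$ in $H^4$ by $O(\lambda^{a-\eps})$. The identity
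\begin{equation}\label{elliptic}
\Delta\partial_t^iw_j=\partial_t^{i+2}w_j+\partial_t^ig_j
\end{equation}
upgrades this to $H^5$, and hence to $C^3$. Repeated use of \eqref{elliptic} and interior elliptic estimates shows that $w_j$ is smooth away from the origin. On disks of radius comparable to $ct$, the same estimates show that all derivatives of $w_j$ are $O(\lambda^{a-\eps})$ outside $\Cone_j(1)$.

The restrictions of $\partial_j^{[k]}(w_0+\sum_{j'}w_{j'})$ to $\ell_j$ lie in $\FF^a$. By Lemma \ref{jets}, we can subtract a free wave to obtain a solution $w$ of $\Box w=g$ for which they vanish. This function obeys the required bounds outside the cones $\Cone_j(1)$, and in $\Cone_j(2)$ each $\partial_t^iw$ is $O(\lambda^{a-\eps})$ in $C^3_x$.

On $\ell_j$, the value, the gradient and the traceless Hessian of $w$ vanish. The remaining second derivative is $\Delta w=\partial_t^2w+g=g$, which is $O(\lambda^{a+2-\eps})$ there, together with its time derivatives. By Taylor's theorem,
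\[ |\partial_t^i\nabla_x^kw|\lesssim\lambda^{a-\eps}\rho^{3-k} \]
for $k\leq3$. The cases $k>3$ follow by induction on $k$, applying interior estimates for $\Delta\partial_t^iw=\partial_t^{i+2}w+\partial_t^ig$ on disks of radius comparable to $\rho$.
\end{proof}

\section{The approximate solution}\label{approx-sec}

\begin{proposition}[Approximate inverse]\label{step}
Let $a\geq3/4$, and let $f\in A^{a,0}$ be a section. Then there is a section $v\in A^{a-1/4,9/4}$ with $\LL v-f\in A^{a+3/4,0}$.
\end{proposition}

\begin{proof}
In the variable $y$, the function $\chi_jf(t,\cdot)$ is a section of the fixed bundle $Q_j^*TN$. Differentiation in $t$ at fixed $y$ is the operator $\partial_t+(\mu_jx)\cdot\nabla_x$. So by \eqref{scale-j}, this section and all of its time derivatives are $O(\lambda^{a-\eps})$ in $S^0$. Let $v_j:=\lambda_j^2H_2(\chi_jf)$, so that $L_jv_j=\chi_jf$, and set $v':=-\sum_j\chi_jv_j$. Since $\lambda_j^2\langle y\rangle^{9/4}=\lambda_j^{-1/4}\rho^{9/4}$, we have $v'\in A^{a-1/4,9/4}$.

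By \eqref{L-split}, in $\Cone_j(1)$ the error $g:=f-\LL v'$ equals $D_t^2v'+R(v',\partial_t\Phi)\partial_t\Phi$, which involves no spatial derivatives of $v'$. Outside these cones all derivatives of $g$ are $O(\lambda^{a-1/4-\eps})$. Hence $g\in A^{a-1/4,9/4}$.

Proposition \ref{outer} gives an $\R^q$-valued $w\in A^{a-1/4,3}$ with $\Box w=g$. The difference $\LL(\Pi w)-\Pi\Box w$ is a sum of terms of the form
\[ \partial\Pi\,\partial w,\qquad\partial^2\Pi\,w,\qquad\partial\Pi\,\partial\Pi\,w,\qquad\partial\Phi\,\partial\Phi\,w, \]
with coefficients in $A^{0,0}$. By \eqref{incl} and \eqref{phi-class}, these lie in $A^{a+3/4,0}$. Since $\Pi g=g$, the section $v:=v'+\Pi w$ has the required properties.
\end{proof}

\begin{theorem}[Approximate solution]\label{approx}
There exist $t_1>0$, a smooth wave map $\psi$ on $[-t_1,t_1]\times\R^2$, and a uniformly small smooth section $\bar u$ on this slab minus the origin, with the following properties.
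\begin{itemize}
\item[(i)] The map $\psi$ equals $p$ outside a compact set and has energy at most $\eps_0$. One has $\exp_\Phi\bar u=\psi$ for $|x|\geq3|t|$.
\item[(ii)] One has $\bar u\in A^{1/2,5/4}$, and in each $\Cone_j(1)$,
\begin{equation}\label{sharp}
\rho^{-1}|\bar u|+|D\bar u|\lesssim b^2\lambda_j\langle y\rangle^{3/4}.
\end{equation}
\item[(iii)] The residual $F:=\PP(\bar u)$ is flat, and is supported in $|x|\leq3|t|$.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{The first correction.} In the variable $y$ we have
\[ \tau(\Phi_j)=-D_t\partial_t\Phi_j=\Lambda_{\mu_j'}Q_j-D_{\Lambda_{\mu_j}}\Lambda_{\mu_j}Q_j. \]
By Lemma \ref{force} and \eqref{scale-j}, this lies in $S^{-1}_\perp$, and its $i^{\rm th}$ time derivative is $O(b^2t^{-i})$ in that space. Set
\[ u_*:=\sum_j\chi_j\lambda_j^2H_1\tau(\Phi_j)\in A^{3/4,5/4}. \]
Then $L_ju_*=\tau(\Phi)$ in $\Cone_j(1)$. From \eqref{phi-class}, \eqref{nonlin} and \eqref{L-split} we obtain $\PP(u_*)\in A^{3/4,0}$. In $\Cone_j(1)$ we also have
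\[ \rho^{-1}|u_*|+|D_xu_*|\lesssim b^2\lambda_j\langle y\rangle^{1/4},\qquad|D_tu_*|\lesssim b\rho\cdot b^2\lambda_j\langle y\rangle^{1/4}. \]
Since $(b\rho)^2=b^2\lambda_j\rho\langle y\rangle$, we have
\begin{equation}\label{brho}
b\rho\lesssim\langle y\rangle^{1/2},
\end{equation}
and so $u_*$ obeys \eqref{sharp}. Every element of $A^{1/2,9/4}$ also obeys \eqref{sharp}, because $\lambda_j\langle y\rangle^{3/4}=\lambda_j^{1/4}\rho^{3/4}$.

\emph{Iteration.} Let $u\in A^{1/2,5/4}$ and $v\in A^{a,9/4}$ with $a\geq1/2$. We claim that
\begin{equation}\label{diff}
\NN(u+v)-\NN(u)\in A^{a+1/2,0}.
\end{equation}
Write $u^*:=(u,u+v)\in A^{1/2,5/4}$. By \eqref{nonlin}, the difference is a combination, with coefficients in $A^{0,0}$, of the terms
\begin{align*}
u^*v\,\tau(\Phi)&\in A^{a+3/2,5/2},&u^*v\,\partial\Phi\,\partial\Phi&\in A^{a+5/2,-1/2},\\
(u^*Dv,\ vDu^*)\,\partial\Phi&\in A^{a+3/2,1/2},&Du^*\,Dv&\in A^{a+1/2,3/2},
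\end{align*}
and $v\,Du^*Du^*\in A^{a+1,11/4}$. The claim follows from \eqref{incl}.

Put $a_i:=1/2+i/4$. By Proposition \ref{step}, \eqref{diff} and induction, there are sections $v_i\in A^{a_i,9/4}$, $i\geq0$, such that
\[ \PP(u_*+v_0+\ldots+v_{i-1})\in A^{a_i+1/4,0} \]
for every $i$. Choose $r_i\to0$ so rapidly that $\chi(|z|/r_i)v_i$ obeys the estimates defining $A^{a_i-1/4,9/4}$ for derivatives of order at most $i$, with $\eps=0$ and with constant $2^{-i}$. Set
\[ u:=u_*+\sum_{i\geq0}\chi(|z|/r_i)v_i. \]
The sum over $i>I$ lies in $A^{a_I,9/4}$. Hence $u-u_*\in A^{1/2,9/4}$, and $u$ obeys (ii). The operator $\LL$ maps $A^{a,9/4}$ to $A^{a,0}$. Combining this with \eqref{diff}, we get $\PP(u)\in A^{a_I,0}$ for every $I$. Thus $\PP(u)$ is flat.

\emph{The exterior.} Outside the light cone we have $\Phi=p$, and all derivatives of $u$ are $O(\lambda^{1/2-\eps})$. So the Cauchy data of $u$ at $t=0$ extend smoothly to $x=0$. Cut these data off to a small disk, and let $\psi=\exp_pu'$ be the corresponding smooth local wave map. Its energy is at most $\eps_0$ if the disk is small enough.

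We claim that $u-u'$ is flat in the region $|x|\geq2|t|$. Let $z$ be a point of this region close to the origin, and consider its domain of dependence down to $t=0$, widened by $|z|/10$. This set lies outside the light cone, at distance comparable to $|z|$ from the origin. On it, all derivatives of $u$ and $u'$ are bounded. Their difference thus solves a linear wave system with bounded smooth coefficients, zero data, and a flat source. The claim follows from local energy estimates, Sobolev embedding and \eqref{scale}.

Now let $\bar u:=u$ for $|x|\leq2|t|$, and $\bar u:=u'+\chi(|x|/|t|-1)(u-u')$ for $|x|\geq2|t|$. This section has all the stated properties when $t_1$ is small.
\end{proof}

\section{Energy estimates}\label{energy-sec}

In this section and the next we work in $t>0$, and $j$ ranges over $J_+$. We study the equation $\PP(\bar u+w)=0$ for small $T$, where $T$ is the time function defined below.

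\subsection{A foliation adapted to the bubbles}

We choose a smooth function $h$ on $\R^2$, constant outside a compact set, such that
\[ h\sim1,\qquad\sup|\nabla h|<1,\qquad h-\xi\cdot\nabla h\sim1, \]
and such that the graph $\{t=h(x)\}$ coincides with the plane $\{t_j=1\}$ near $\ell_j$. To obtain it, start with $\omega(\langle\xi\rangle)$, where $\omega$ is smooth, concave and non-decreasing, equals the identity on a long interval $[0,s_0]$, and is eventually constant. This has the three displayed properties. Its graph is tangent to $\{t_j=1\}$ at $\ell_j$, so a $C^1$-small modification near these points gives $h$. We take $c$ so small that the graph and the plane agree in $\Cone_j(4)$.

The surfaces $\Sigma_T:=\{t=Th(x/T)\}$, $T>0$, are uniformly spacelike and foliate $\{t>0\}$, with lapse comparable to $1$. Their future unit normal $n$ obeys $\partial n=O(1/T)$. In $\Cone_j(4)$ we have $T=t_j$ and $n=\partial_{t_j}$.

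From now on $\lambda,b,\lambda_j,\mu_j$ are evaluated at $T$, and $\|\cdot\|$ is the norm of $L^2(\Sigma_T)$. We write $D_\Sigma$ for the tangential part of $D$, and $D^k$ for the collection of all spacetime covariant derivatives of order $k$. We use $C_k$ for constants that depend on $k$ and may change from line to line.

\subsection{Norms}

Define
\[ X:=\sum_j\chi(200b|x_j|)\,(\mu_jx_j)\cdot\nabla_{x_j},\qquad V:=n+X, \]
where the $j^{\rm th}$ term is restricted to $\Cone_j(1)$. It is supported well inside that cone, since $Tb\to\infty$. We call $\{|x_j|\leq1/200b\}\cap\Cone_j(1)$ the $j^{\rm th}$ \emph{core}.

Let $\eta$ be a smooth function that equals $1/2$ outside the cones $\Cone_j(1/2)$, obeys $|D_\Sigma\eta|\lesssim b$ everywhere, and satisfies
\[ \tfrac14\min(100b\rho,1)\leq\eta\leq\tfrac12\min(100b\rho,1) \]
inside these cones. Then $|X|\leq\eta/10$, and $\eta\gtrsim1$ outside the cores.

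Let $\nu$ range over the negative modes of all the outgoing spheres. If $Y_\nu$ belongs to $Q_j$, set
\[ Z_\nu:=\chi(2|x_j|/ct_j)\lambda_j^{-1}Y_\nu(y),\qquad\sigma_\nu:=\kappa_\nu/\lambda_j, \]
and
\[ a_\nu:=\int_{\Sigma_T}\langle w,Z_\nu\rangle,\qquad a_\nu^\pm:=a_\nu'\pm\sigma_\nu a_\nu. \]
Our main norm is
\[ \|w\|_*^2:=\|D_nw\|^2+\|\eta D_\Sigma w\|^2+b^2\|w\|^2+\sum_\nu\sigma_\nu^2a_\nu^2. \]
We also use
\[ M_k:=\sum_{i\leq k+1}\|D^iw\|,\qquad\|F\|_k:=\sum_{i\leq k}\|D^iF\|_{L^2\cap L^\infty(\Sigma_T)}. \]
Note that $M_0\lesssim\lambda^{-2}\|w\|_*$, and that $\|D^iw\|_{L^\infty}\lesssim\lambda^{-C_i}M_{i+1}$ by Sobolev embedding. On the support of $F$ we have $|z|\sim T$, so $\|F\|_k$ is smaller than every power of $\lambda$.

\subsection{The equation}

Let $\Pot w:=R(w,\partial_{x_j^l}\Phi)\partial_{x_j^l}\Phi$ in $\Cone_j(4)$, and $\Pot:=0$ elsewhere. This is a smooth field of symmetric endomorphisms.

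\begin{lemma}[Structure of the equation]\label{structure}
The equation $\PP(\bar u+w)=0$ has the form
\begin{equation}\label{w-eq}
D^\alpha D_\alpha w+\Pot w=-G,\qquad G=F+Bw+B^\alpha D_\alpha w+\mathcal Q(w),
\end{equation}
where $|B|\lesssim b^2$ and $|B^\alpha|\lesssim b\eta$. The term $\mathcal Q(w)$ is a quadratic form in $(w,Dw)$ with coefficients smooth in $(z,w)$. The derivatives of order $k$ of all the coefficients are $O(\lambda^{-C_k})$.
\end{lemma}

\begin{proof}
We have
\[ G=F+(\LL-D^\alpha D_\alpha-\Pot)w+\NN(\bar u+w)-\NN(\bar u). \]
The second term is $O(b^2|w|)$, since $|\partial_{t_j}\Phi|\lesssim b$ in $\Cone_j(4)$. We expand the remaining difference about $w=0$. By \eqref{nonlin},
\begin{align*}
|B|&\lesssim b^2+|\bar u|(|\tau(\Phi)|+|\partial\Phi|^2)+|\partial\Phi||D\bar u|+|D\bar u|^2,\\
|B^\alpha|&\lesssim|\bar u||\partial\Phi|+|D\bar u|.
\end{align*}
Outside the cones $\Cone_j(1)$, the quantities $\bar u,D\bar u,\partial\Phi,\tau(\Phi)$ are all bounded, which suffices. Inside, $|\tau(\Phi)|\lesssim b^2$, and \eqref{brho} gives
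\begin{equation}\label{dphi}
|\partial\Phi|\lesssim\lambda_j^{-1}\langle y\rangle^{-2}(1+b\rho)\lesssim\lambda_j^{-1}\langle y\rangle^{-3/2}.
\end{equation}
Using \eqref{sharp}, we find $|B|\lesssim b^2$ and
\[ |B^\alpha|\lesssim b^2\lambda_j^{1/4}\rho^{3/4}\lesssim\min(b^2\rho,1)\lesssim b\eta. \]
The remaining assertions follow from \eqref{phi-class} and Theorem \ref{approx}.
\end{proof}

In the rest of this section, $w$ is a uniformly small solution of \eqref{w-eq} with all $M_k$ finite. Define
\begin{align*}
\T_{\alpha\beta}&:=\langle D_\alpha w,D_\beta w\rangle-\tfrac12g_{\alpha\beta}\big(\langle D^\gamma w,D_\gamma w\rangle-\langle\Pot w,w\rangle\big),\\
\EE&:=\int_{\Sigma_T}\T(n,V)=\tfrac12\|D_nw\|^2+\tfrac12\mathfrak q(w)+\int_{\Sigma_T}\langle D_nw,D_Xw\rangle,
\end{align*}
where $g$ is the Minkowski metric and $\mathfrak q(w):=\int_{\Sigma_T}|D_\Sigma w|^2-\langle\Pot w,w\rangle$.

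\begin{proposition}[Almost conservation]\label{conservation}
We have $|\EE'|\lesssim b\|w\|_*^2+\|G\|\|w\|_*$.
\end{proposition}

\begin{proof}
From \eqref{w-eq} and the identity $[D_\alpha,D_\beta]=R(\partial_\alpha\Phi,\partial_\beta\Phi)$, we compute
\begin{equation}\label{div}
\begin{split}
\partial^\alpha(\T_{\alpha\beta}V^\beta)&=-\langle G,D_Vw\rangle+\T_{\alpha\beta}\partial^\alpha V^\beta\\
&\quad+\langle D^\alpha w,R(\partial_\alpha\Phi,V\Phi)w\rangle+\tfrac12\langle(D_V\Pot)w,w\rangle.
\end{split}
\end{equation}
By the divergence theorem, it suffices to bound the right-hand side in $L^1(\Sigma_T)$. The first term is acceptable, since $\|D_Vw\|\lesssim\|w\|_*$. Outside the cores we have $|\partial V|\lesssim b$, $|\partial\Phi|+|\partial^2\Phi|\lesssim1$ and $\eta\gtrsim1$, so the other terms are acceptable there.

In the $j^{\rm th}$ core we have $V=\partial_t+(\mu_jx)\cdot\nabla_x$, which annihilates $y$. Hence $V\Phi=0$. Since $\Pot$ is $\lambda_j^{-2}$ times a function of $y$, we also have $D_V\Pot=-2(\operatorname{Re}\mu_j)\Pot$. The symmetric part of the spatial derivative of $V$ is $\operatorname{Re}\mu_j$ times the identity, and
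\[ \T_{11}+\T_{22}=|D_tw|^2+\langle\Pot w,w\rangle. \]
The two terms containing $\Pot$ therefore cancel, and the last three terms of \eqref{div} add up to
\[ (\operatorname{Re}\mu_j)|D_tw|^2-\langle D_tw,(\mu_j'x)\cdot D_xw\rangle. \]
This is acceptable because $|\mu_j'x|\lesssim b^2\rho\lesssim b\eta$.
\end{proof}

\begin{lemma}[Coercivity]\label{coercive}
We have
\[ \|w\|_*^2\leq5\EE+O\Big(b^2\|w\|^2+\sum_\nu\sigma_\nu^2a_\nu^2\Big). \]
\end{lemma}

\begin{proof}
Write $1=\eta^2+\eta_0^2+\sum_j\eta_j^2$ on $\Sigma_T$, with non-negative functions whose gradients are $O(b)$. We take $\eta_j$ to be supported in $\Cone_j(1)$, and $\eta_0$ to vanish on each $\Cone_j(1/2)$. Expanding the squares gives
\[ \mathfrak q(w)=\mathfrak q(\eta w)+\mathfrak q(\eta_0w)+\sum_j\mathfrak q(\eta_jw)+O(b^2\|w\|^2). \]
Since $|\Pot|\lesssim\rho^{-2}$ in the cones, we have $(\eta^2+\eta_0^2)|\Pot|\lesssim b^2$. Consequently
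\[ \mathfrak q(\eta w)+\mathfrak q(\eta_0w)\geq\tfrac12\|\eta D_\Sigma w\|^2-O(b^2\|w\|^2). \]
Next, $\eta_j$ differs from the cutoff in $Z_\nu$ by $O(b^2\rho^2)$. The inner product of $\eta_jw$ with $\lambda_j^{-1}Y_\nu(y)$ is thus $a_\nu+O(b^2\lambda_j^2\|w\|)$. By Lemma \ref{negative},
\[ \sum_j\mathfrak q(\eta_jw)\geq-O\Big(b^2\|w\|^2+\sum_\nu\sigma_\nu^2a_\nu^2\Big). \]
Finally, the last term of $\EE$ is at most $\frac1{20}(\|D_nw\|^2+\|\eta D_\Sigma w\|^2)$ in magnitude. Adding these estimates gives the claim.
\end{proof}

\begin{lemma}[Dynamics of the negative modes]\label{modes}
We have
\[ (a_\nu^\pm)'=\pm\sigma_\nu a_\nu^\pm+O(b\|w\|_*+\|G\|). \]
\end{lemma}

\begin{proof}
On the support of $Z_\nu$, equation \eqref{w-eq} reads $D_t^2w=G-L_jw$. Since $Y_\nu$ is Schwartz, we have $\|L_jZ_\nu+\sigma_\nu^2Z_\nu\|\lesssim1$ and $\|D_t^iZ_\nu\|\lesssim b^i$. Differentiating $a_\nu$ twice, we obtain
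\[ a_\nu''=\sigma_\nu^2a_\nu+O(\|G\|+b\|D_nw\|+b^2\|w\|). \]
As $\sigma_\nu'=O(b\sigma_\nu)$, the claim follows.
\end{proof}

For higher derivatives a crude estimate is enough.

\begin{lemma}[Higher derivatives]\label{higher}
Let $k\geq1$ and $k_*:=\max(4,k-1)$, and suppose that $M_{k_*}\lesssim1$. Then there is a quantity $E_k\sim\|D^{k+1}w\|$ such that
\[ E_k'\lesssim(b+\lambda^{-C_k}M_{k_*})E_k+\lambda^{-C_k}(M_{k-1}+\|F\|_k). \]
\end{lemma}

\begin{proof}
Let $E_k^2:=\|D_nD^kw\|^2+\|D_\Sigma D^kw\|^2$. The identity \eqref{div}, applied to $D^kw$ with multiplier $n$ and no potential, gives
\[ E_k'\lesssim bE_k+\lambda^{-C_k}M_{k-1}+\|D^\alpha D_\alpha D^kw\|. \]
We now apply $D^k$ to \eqref{w-eq}. The commutator with $D^\alpha D_\alpha$ involves at most $k$ derivatives of $w$. So does every linear term other than $B^\alpha D_\alpha D^kw$. These terms contribute $O(\lambda^{-C_k}M_{k-1}+bE_k)$ in total.

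Each term of $D^k\mathcal Q(w)$ contains at least two factors $D^iw$, with $i\leq k+1$. All but at most one of them have $i\leq\lfloor k/2\rfloor+1\leq k_*-1$. We place the factor of highest order in $L^2$ and the others in $L^\infty$. This gives $\|D^k\mathcal Q(w)\|\lesssim\lambda^{-C_k}M_{k_*}M_k$, which is acceptable.
\end{proof}

\section{Repairing the approximate solution}\label{repair-sec}

\begin{theorem}[Repair]\label{repair}
There exist $T_0>0$ and a smooth solution $w$ of $\PP(\bar u+w)=0$ for $0<T\leq T_0$, such that $M_k\lesssim\lambda^s$ for all $k,s\geq0$.
\end{theorem}

We prove this by solving from a sequence of times $T_i\to0$. We choose, in order, a large exponent $P_0$, a small $\delta>0$, a large integer $P$, and a small $T_0$. Until Section \ref{limit-sec}, implied constants are independent of these parameters and of $i$.

\subsection{A weight}

For each integer $k\geq P$, choose $A_k$ such that $\|F\|_4\leq A_k\lambda^k$ on $(0,T_0]$. As $T_0$ is small, we may take $A_P=1$. By enlarging the other constants, we may assume for $k>P$ that $A_k\lambda^k>\lambda^P$ whenever $1/k\leq T\leq T_0$. Set
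\[ m:=\min_{k\geq P}A_k\lambda^k. \]
Locally this is a minimum of finitely many functions. It is smaller than a constant multiple of every power of $\lambda$, and
\begin{equation}\label{m-prop}
\|F\|_4\leq m\leq\lambda^P,\qquad Pb\leq m'/m\leq b/T,
\end{equation}
where $m'$ denotes either one-sided derivative. Since $b$ is decreasing, $(m/b)'\geq Pm$. Hence
\begin{equation}\label{m-int}
\int_0^Tm\leq\frac m{Pb},\qquad\int_0^Tbm^2\leq\frac{m^2}{2P}.
\end{equation}

\subsection{The bootstrap}

Let $\alpha=(\alpha_\nu)$ obey $|\alpha|\leq\delta m(T_i)$. On $\Sigma_{T_i}$, take $w$ and $D_nw$ to be the linear combinations of the $Z_\nu$ for which
\[ a_\nu^+=\alpha_\nu,\qquad a_\nu^-=0. \]
These exist and depend linearly on $\alpha$, because the $Z_\nu$ are almost orthonormal. The coefficients of $Z_\nu$ in $w$ and in $D_nw$ are $O(|\alpha|/\sigma_\nu)$ and $O(|\alpha|)$ respectively. At time $T_i$ we therefore have
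\begin{equation}\label{initial}
\|w\|_*^2+|\EE|\lesssim\delta^2m^2,\qquad M_k\lesssim\lambda^{-C_k}(m+\|F\|_k),
\end{equation}
where the higher normal derivatives are computed from \eqref{w-eq}.

Equation \eqref{w-eq} is a semilinear wave system with smooth coefficients. It has a unique smooth local solution, which depends continuously on $\alpha$ and continues for as long as $w$ and $Dw$ stay uniformly small. Consider the conditions
\begin{align}
\|w\|_*&\leq m,\qquad M_4\leq\lambda^{P_0},\label{boot-1}\\
|a^+|&\leq\delta m.\label{boot-2}
\end{align}
By \eqref{initial} they hold at $T_i$.

\begin{lemma}[Improvement]\label{improve}
Suppose that \eqref{boot-1} and \eqref{boot-2} hold on an interval $[T_i,T_*]$ with $T_*\leq T_0$. Then both inequalities in \eqref{boot-1} are strict on this interval. At any time in it for which $|a^+|=\delta m$, the one-sided derivatives of $|a^+|/m$ are positive.
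\end{lemma}

\begin{proof}
For $P_0$ large we have $\|\mathcal Q(w)\|\lesssim\lambda^{-C_0}M_4M_0\lesssim m$. Thus $\|G\|\lesssim bm$ by Lemma \ref{structure}, and Lemma \ref{modes} gives
\[ (a_\nu^\pm/m)'=(\pm\sigma_\nu-m'/m)\,a_\nu^\pm/m+O(b). \]
By \eqref{scale}, \eqref{scale-j} and \eqref{m-prop}, $\sigma_\nu$ is much larger than $m'/m+b/\delta$ when $T_0$ is small. This proves the last assertion. It also shows that $|a_\nu^-|/m$ is decreasing whenever it equals $\delta$. Hence $|a_\nu^-|\leq\delta m$, and so $\sigma_\nu|a_\nu|\leq\delta m$.

Next, $\frac d{dT}\|w\|\lesssim\|D_nw\|+T^{-1}\|w\|\lesssim m$. From this, Proposition \ref{conservation}, \eqref{m-int} and \eqref{initial}, we obtain
\[ b\|w\|\lesssim(\delta+P^{-1})m,\qquad|\EE|\lesssim(\delta^2+P^{-1})m^2. \]
Lemma \ref{coercive} now gives $\|w\|_*^2\lesssim(\delta^2+P^{-1})m^2$. Hence $\|w\|_*\leq m/2$ if $\delta$ is small and $P$ is large.

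Finally, for $1\leq k\leq4$ and $P_0$ large, Lemma \ref{higher} reads
\[ E_k'\lesssim bE_k+\lambda^{-C_k}(M_{k-1}+m). \]
The first term on the right is removed by an integrating factor $\lambda^{-C_k}$. The function $\lambda^{-C}m$ is non-decreasing whenever $C\leq P$. Starting from $M_0\lesssim\lambda^{-2}m$ and using \eqref{initial}, we conclude by induction that $M_4\lesssim\lambda^{-C_4}m$, with $C_4$ independent of $P_0$ and $P$. Thus $M_4\leq\lambda^{P_0}/2$ if $P$ is large and $T_0$ is small.
\end{proof}

\begin{lemma}[Shooting]\label{shoot}
For each $i$ there is a choice of $\alpha$ for which the solution exists and obeys \eqref{boot-1} on all of $[T_i,T_0]$.
\end{lemma}

\begin{proof}
If there are no negative modes, this is immediate from Lemma \ref{improve}. Otherwise, suppose that the claim fails. For each $\alpha$, let $T(\alpha)<T_0$ be the last time up to which \eqref{boot-1} and \eqref{boot-2} hold. By Lemma \ref{improve}, \eqref{boot-1} is strict up to that time, and $|a^+|/m$ first reaches $\delta$ at $T(\alpha)$, crossing this level transversally. Therefore $T(\alpha)$ is continuous in $\alpha$, and equals $T_i$ when $|\alpha|=\delta m(T_i)$. The map
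\[ \alpha\mapsto\frac{m(T_i)}{m(T(\alpha))}\,a^+(T(\alpha)) \]
is then a retraction of a closed ball onto its boundary, contradicting Brouwer's theorem.
\end{proof}

\subsection{Passing to the limit}\label{limit-sec}

Let $w^{(i)}$ be the solutions given by Lemma \ref{shoot}. We claim that they obey $M_k\lesssim\lambda^s$ for all $k$ and $s$, uniformly in $i$. For $k\leq4$ this follows from the bound $M_4\lesssim\lambda^{-C_4}m$ just proven. Let $k\geq5$, and assume the claim for $k-1$. Then Lemma \ref{higher} gives
\[ E_k'\leq C_kbE_k+O(\lambda^s) \]
for every $s$, with $C_k$ independent of $s$ and $i$. We integrate with the factor $\lambda^{-C_k}$, use \eqref{initial}, and take $s$ large. This closes the induction.

By Sobolev embedding and the Arzel\`a--Ascoli theorem, a subsequence of the $w^{(i)}$ converges locally with all derivatives. The limit solves \eqref{w-eq} and obeys the same bounds. This proves Theorem \ref{repair}.

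\section{Conclusion of the argument}\label{conclusion}

\subsection{Proof of Theorem \ref{main}}

Let $\bar u$ and $\psi$ be as in Theorem \ref{approx}. Apply Theorem \ref{repair} in $t>0$ and, after reversing time, in $t<0$. Every derivative of the resulting section $w$ is smaller than every power of $\lambda(|t|)$, uniformly in $x$. Setting $w=0$ at $t=0$, we see that
\[ \phi:=\exp_\Phi(\bar u+w) \]
is a smooth wave map on a slab $[-t_0,t_0]\times\R^2$ with the origin removed. It has the same Cauchy data as $\psi$ on $\{t=0,\ x\neq0\}$. Property (i) follows from finite speed of propagation.

Now work inside the light cone. By \eqref{sharp}, \eqref{dphi} and the fact that $\bar u\in A^{1/2,5/4}$, the function $\phi-\Phi$ and its first derivatives are $O(\lambda^{1/4-\eps})$. The function $\Phi_j-p$ and its derivatives are $O(\lambda^{1-\eps})$ outside $\Cone_j(1)$. Hence $\Phi-p-\sum_{j\in J_\pm}(\Phi_j-p)$ and its first derivatives are $O(\lambda^{1-\eps})$. This proves (ii).

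The energy of $\phi$ is constant on each side of $t=0$, so for (iii) we may let $t\to0$. The energy outside the light cone tends to $\E(\psi)$. Inside, we use (ii). The energy of $\Phi_j$ in the region $|x_j|\geq\lambda^{1/2}$ tends to zero. In the region $|x_j|\leq\lambda^{1/2}$ of a time slice, $\zeta_j$ is constant up to a factor $1+o(1)$, and $\partial_{t_j}\Phi_j$ tends to zero in $L^2$. The energy there thus tends to that of the Lorentz transform of $Q_j$ with velocity $v_j$. Writing $\gamma:=(1-|v_j|^2)^{-1/2}$ and using conformality, this energy is
\[ \frac{\gamma^2(1+|v_j|^2)+1}{2\gamma}\,\E(Q_j)=\gamma\,\E(Q_j). \]
This proves (iii). \qed

\subsection{Proof of Corollary \ref{sphere}}

Fix $p\in N$. By uniformisation, there are conformal diffeomorphisms $Q_j:S^2\to N$ of degree $d_j$ with $Q_j(\infty)=p$. They are harmonic, and by Lemma \ref{ex-lem} they are admissible after a translation. Place them on the incoming rays $\{x=v_jt,\ t<0\}$, and set
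\[ \theta_j(t):=\sqrt{-1}\,\log t+j\log t\,\sin(\log|\log t|). \]
Apply Theorem \ref{main}, and use the data of $\phi$ at time $-t_0$. \qed

\subsection{Proof of Corollary \ref{nonunique}}

Apply Theorem \ref{main} with one incoming and one outgoing copy of the admissible sphere, both at rest. Let $\phi'$ equal $\phi$ for $t<0$ and $\psi$ for $t\geq0$. By (i), both $\phi$ and $\phi'$ are smooth wave maps away from the origin, and they have the same data at $-t_0$. By (iii), the energy of $\phi$ takes the same value at all $t\neq0$, while the energy of $\phi'$ drops at $t=0$.

It remains to check that both solve the equation across the origin in the sense of distributions. In $\R^q$, the equation expresses $\Box\phi$ as a quadratic form in $\partial\phi$ with bounded coefficients, and this expression is locally integrable. Multiply a test function by $1-\chi(|z|/s)$. The terms in which the cutoff is differentiated are bounded by a multiple of
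\[ s^{-1}\int_{|z|\leq2s}|\partial\phi|\ dz, \]
which is $O(s)$ by the energy bound and the Cauchy--Schwarz inequality. Now let $s\to0$. The same argument applies to $\phi'$. \qed

\appendix

\section{Examples of admissible spheres}\label{examples}

Call a harmonic sphere \emph{nondegenerate} if it is an immersion, and its only Jacobi fields on $S^2$ are the fields $dQ(v)$ with $v$ a conformal vector field. Moore \cite{moore} proved that, for a generic metric on a compact connected manifold of dimension at least four, every prime minimal two-sphere is nondegenerate.

\begin{lemma}\label{ex-lem}
Conditions (i) and (ii) of Definition \ref{adm} hold if $Q$ is
\begin{itemize}
\item[(a)] nondegenerate;
\item[(b)] a conformal diffeomorphism onto a Riemannian two-sphere; or
\item[(c)] a conformal diffeomorphism onto an equatorial two-sphere of a round sphere.
\end{itemize}
\end{lemma}

\begin{proof}
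Condition (i) is clear. As in Lemma \ref{inverse}, a Jacobi field $Y=O(|y|^{-2})$ extends smoothly to $S^2$ and vanishes to second order at $\infty$. The conformal vector fields with this property are the constant fields on $\R^2$. This gives (a).

For (b), let $\xi$ be a local complex coordinate. The Jacobi equation implies that $\langle D_\xi Y,\partial_\xi Q\rangle\,d\xi^2$ is a holomorphic quadratic differential on $S^2$, so it vanishes. Writing $Y=v\,\partial_\xi Q+\bar v\,\partial_{\bar\xi}Q$, and using that $Q$ is conformal and harmonic, we find
\[ 0=\langle D_\xi Y,\partial_\xi Q\rangle=(\partial_\xi\bar v)\,|\partial_\xi Q|^2. \]
Thus $v$ is holomorphic, and $Q$ is nondegenerate.

In case (c), the tangential and normal parts of $Y$ are separately Jacobi fields. The tangential part is covered by (b). In a parallel frame, the normal components solve $\Delta_{S^2}f+2f=0$. They are therefore restrictions of linear functions, and can vanish to second order at a point only if they are zero.
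\end{proof}

\end{document}
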